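\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{In which dimensions must a stable minimal surface in a flat torus be holomorphic?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Micallef proved that a closed orientable stable minimal surface in a flat
four-torus is a holomorphic curve. We show that dimension four is optimal:
every flat torus of dimension at least five contains an immersed stable minimal
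surface of genus five which is not holomorphic. We also construct a properly
embedded, stable, non-holomorphic minimal surface of finite total curvature in
$\R^7$. The examples come from a sixteen-sheeted branched covering of the
sphere. Its commuting involutions split the second variation into eleven
blocks, whose positivity reduces to explicit inequalities for the periods of
one elliptic curve.
\end{abstract}

\section{Introduction and main results}
\subsection{Stable surfaces and holomorphic curves}
Let $\Sigma$ be a connected Riemann surface and let $X$ be a conformal minimal
immersion of $\Sigma$ into $\R^n$ or into a flat torus $\R^n/L$. Then
$\Phi=2\partial X$ is a $\C^n$-valued holomorphic $1$-form with
$\Phi\cdot\Phi=0$, where the dot is the complex bilinear product. The immersion
is \emph{stable} if the second variation of area is non-negative for all
compactly supported variations. We call it \emph{holomorphic} if
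\begin{equation}\label{hol}
\Phi(P)\cdot\Phi(P')=0\qquad\text{for all }P,P'\in\Sigma .
\end{equation}
Thus the values of $\Phi$ span an isotropic subspace. Equivalently, a lift of
$X$ lies in an even-dimensional affine subspace and is holomorphic for an
orthogonal complex structure on it. Such immersions are stable by Wirtinger's
inequality. For which $n$ does the converse hold?

For closed surfaces in flat tori, Micallef proved the converse when $n\le4$
\cite{M1}, and for all $n$ when $\Sigma$ is hyperelliptic \cite{M2}. Arezzo and
Micallef \cite{AM} found counterexamples in dimension eight and higher by
deforming holomorphic curves; see also Ejiri \cite{E}. To our knowledge no
counterexample was known below dimension seven, so that the cases $n=5,6$ were
open. Orientability matters here, since Ross \cite{R} found stable non-flat
one-sided surfaces in three-tori.

For complete surfaces of finite total curvature in $\R^n$, the converse holds
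if $n\le4$ or if the genus is zero \cite{M1}. It fails in $\R^{21}$, by a genus
two example of Arezzo, Micallef and Pirola \cite{AMP}.

The purpose of this paper is to settle the question for flat tori, and to bring
the Euclidean counterexample down to $\R^7$.

\subsection{The Humbert curve}
Put $\lambda_k=e^{2\pi ik/5}$, $k\in\Z_5$. Let $C$ be the compact Riemann
surface whose function field is generated by the functions
$\sqrt{(t-\lambda_j)/(t-\lambda_k)}$. It is a Galois covering of the $t$-sphere
with group $H\cong\Z_2^4$, ramified with index two over the five points
$\lambda_k$. By the Riemann--Hurwitz formula $C$ has genus five. Coverings of
this kind are known as Humbert curves. The forms
$$
\omega_k=\frac{dt}{\sqrt{p_k(t)}},\qquad p_k(t)=\frac{t^5-1}{t-\lambda_k},
$$
are holomorphic on $C$, and $\omega_k$ vanishes only over $\lambda_k$. Set
\begin{equation}\label{data}
\begin{gathered}
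\alpha=-0.365,\qquad \beta=0.355,\qquad
w_k=\alpha\lambda_k^{-1}+\beta\lambda_k,\\
c_k=\lambda_k^2(1+w_k),\qquad \phi_k=\sqrt{c_k}\,\omega_k,\qquad
\phi=(\phi_0,\dots,\phi_4).
\end{gathered}
\end{equation}
Since $\sum c_k=\sum c_k\lambda_k=0$, we have
$$
\phi\cdot\phi=\frac{dt^2}{t^5-1}\sum_k c_k(t-\lambda_k)=0 .
$$
Hence $\re\int\phi$ is a conformal minimal immersion into $\R^5$, defined on
$C$ up to translations.

\subsection{Main results}
A surface in a torus is \emph{full} if it lies in no translate of a proper
subtorus. Our first result is

\begin{theorem}\label{torus}
Let $T$ be any flat torus of dimension $n\ge5$. There is a stable minimal
immersion of a closed orientable surface of genus five into $T$ which is not
holomorphic. Its only Jacobi fields are those induced by translations. If
$n\le10$, it can be chosen full.
\end{theorem}

Together with Micallef's theorem, this shows that all closed orientable stable
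minimal surfaces in a given flat torus are holomorphic if and only if its
dimension is at most four.

\begin{theorem}\label{euclid}
There is a complete, properly embedded, orientable, stable minimal surface in
$\R^7$ which is not holomorphic. It has genus five, one end and finite total
curvature.
\end{theorem}

In $\R^5$ we obtain a complete example with finitely many branch points (Remark
\ref{branched}). We do not know whether unbranched complete examples exist in
$\R^5$ or $\R^6$.

Both theorems are deduced from a list of numerical inequalities. Let $\Gamma$
be the period lattice of $\omega_0$ on the elliptic curve
$y^2=p_0(t)=t^4+t^3+t^2+t+1$, let $A$ be the area of $\C/\Gamma$, and let
$\zeta$ be the Weierstrass zeta function of $\Gamma$. Define $G$ by requiring
that $\zeta(u)-Gu-\pi\bar u/A$ be $\Gamma$-periodic. Put $\kappa=2\pi/A$,
$x_j=\cos(2\pi j/5)$ and
\begin{equation}\label{Z}
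Z_{j,l}=x_j+4G-\tfrac16+\Bigl(x_j\bigl(4G-\tfrac23\bigr)-1\Bigr)w_l,
\qquad j=1,2,\quad l\in\Z_5 .
\end{equation}

\begin{prop}\label{num}
For $j=1,2$ and all $l\in\Z_5$,
\begin{equation}\label{ineq1}
|Z_{j,l}|<\kappa\bigl(|c_{l+j}|+|c_{l-j}|\bigr).
\end{equation}
Moreover,
\begin{equation}\label{ineq2}
0.365\,\bigl|2G-\tfrac13\bigr|+\bigl|2G+\tfrac16\bigr|<\kappa\min_k|c_k| .
\end{equation}
\end{prop}

The deduction occupies Sections \ref{sec:sym} and \ref{sec:proof}. Proposition
\ref{num} is proved in Section \ref{sec:num} by a computation that can be done
by hand.

The strategy comes from the work of Jakobson, Levitin, Nadirashvili, Nigam and
Polterovich \cite{JLNNP} on the first eigenvalue in genus two. They view the
Bolza surface as a branched covering of the sphere and diagonalize a
commutative group of involutions. This reduces a spectral inequality on the
surface to a numerical one on the base, which Nayatani and Shoda \cite{NS}
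later proved by computing periods. We apply this scheme to the Jacobi operator
in codimension three, with fifteen double coverings in place of one.

The other ingredients also have a history. Lemma \ref{second} is a form of the
comparison between the second variations of area and energy; see
\cite{E,EM,MSS}, and \cite{ES} for its use in three-tori. The kernel $\cK$ of
Section \ref{sec:kernel} is, up to a constant, the second fundamental form of
the Torelli map as described in \cite{CPT,CFG}. In Section \ref{sec:euclid} we
change the surface while keeping its Gauss map, a device familiar in $\R^3$
\cite{MR}.

\section{Symmetries}\label{sec:sym}
In a local coordinate $z$ we identify forms and differentials with their
coefficients, and we integrate against Lebesgue measure in $z$. For instance,
$\|b\|^2=\int|b|^2$ for a form $b$ of type $(1,0)$ or $(0,1)$.

\subsection{The covering group}
For a subset $I\subset\Z_5$ of even cardinality, $H$ acts on
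$\prod_{k\in I}\sqrt{t-\lambda_k}$ by a character $\chi_I$. These are all
sixteen characters of $H$, and $\chi_I\chi_J=\chi_{I\triangle J}$. For
$I\ne\emptyset$, the quotient $C_I=C/\ker\chi_I$ is the double covering of the
sphere branched at the points $\lambda_k$, $k\in I$. It is rational if $|I|=2$
and elliptic if $I=I_k:=\Z_5\setminus\{k\}$.

The form $\omega_k$ comes from $C_{I_k}$ and has character $\chi_{I_k}$. The
substitution $t\mapsto\lambda_kt$ turns $\omega_k^2$ into
$\lambda_k^3\omega_0^2$. So the lattice of $\omega_k$ on $C_{I_k}$ is a rotated
copy of $\Gamma$, with constants $A$ and $\lambda_k^{-3}G=\lambda_k^2G$ in
place of $A$ and $G$. Since $C\to C_{I_k}$ has degree eight, the $\omega_k$
form an orthogonal basis of holomorphic $1$-forms on $C$ with
\begin{equation}\label{norm}
\|\omega_k\|^2=8A .
\end{equation}
The twelve holomorphic quadratic differentials
\begin{equation}\label{basis}
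q_0=\frac{dt^2}{t^5-1},\qquad q_1=\frac{t\,dt^2}{t^5-1},\qquad
q_{j,l}=\omega_{l+j}\,\omega_{l-j}\quad(j=1,2,\ l\in\Z_5)
\end{equation}
are independent, because $q_0,q_1$ are invariant and the $q_{j,l}$ have
distinct non-trivial characters $\chi_{\{l+j,l-j\}}$. As $3\cdot5-3=12$, they
form a basis.

\subsection{Even and odd parts of the Schiffer kernel}
On a compact Riemann surface, a smooth $(0,1)$-form $b$ has the orthogonal
decomposition $b=\db F+\bar\psi$, where $F$ is a function and $\psi$ is a
holomorphic $1$-form. One has
\begin{equation}\label{schiffer}
F_z(z)=-\frac1\pi\,\mathrm{p.v.}\!\int\eta(z,z')\,b(z'),
\end{equation}
where $\eta$ is the \emph{Schiffer kernel}, a constant multiple of
$\partial_z\partial_{z'}$ of the Green function (see \cite{SS}). It is a
symmetric meromorphic bidifferential, invariant under automorphisms, whose only
singularity is $dz\,dz'/(z-z')^2$ along the diagonal. On the sphere and on
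$\C/\Gamma$ it equals, respectively,
$$
\frac{dt\,dt'}{(t-t')^2}\qquad\text{and}\qquad
\bigl(\wp(u-u')+G\bigr)\,du\,du' .
$$
The decomposition of $b$ commutes with holomorphic pull-back. Hence, by
\eqref{schiffer}, the sum of the pull-backs of $\eta$ in the first variable
under a finite group of automorphisms is the Schiffer kernel of the quotient.

On $C$ we write
$$
16\,\eta=\sum_I\eta_I,\qquad
\eta_I(P,P')=\sum_{g\in H}\chi_I(g)\,\eta(gP,P').
$$
Then $\eta_I$ has character $\chi_I$ in each variable, and
$\eta_\emptyset=dt\,dt'/(t-t')^2$.

\begin{lemma}\label{S}
Let $I\neq\emptyset$. Away from the ramification points,
$\eta_I-\eta_\emptyset$ is regular on the diagonal. Its restriction to the
diagonal is $S_I(t)\,dt^2$, where
$$
S_{\{j,k\}}=\frac18\Bigl(\frac1{t-\lambda_j}-\frac1{t-\lambda_k}\Bigr)^2,\qquad
S_{I_k}=\frac2{p_k}\Bigl(\frac{(p_k')^2}{16p_k}-\frac{p_k''}{12}
+\lambda_k^2G\Bigr).
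$$
\end{lemma}

\begin{proof}
Let $\eta^I$ be the Schiffer kernel of $C_I$ and let $\iota$ exchange its two
sheets. Then
$$
\eta_\emptyset=\eta^I(P,P')+\eta^I(\iota P,P'),\qquad
\eta_I=\eta^I(P,P')-\eta^I(\iota P,P').
$$
Therefore $S_I\,dt^2=-2\eta^I(\iota P,P)$.

For $I=\{j,k\}$ use the coordinate $v=\sqrt{(t-\lambda_j)/(t-\lambda_k)}$. Then
$\iota v=-v$, and $S_I\,dt^2=\frac12(dv/v)^2$.

For $I=I_k$ let $u$ be the integral of $\omega_k$ from a ramification point.
Then $\iota u=-u$, and $S_I\,dt^2=2(\wp(2u)+\lambda_k^2G)\,du^2$, where $\wp$
belongs to the lattice of $\omega_k$. It remains to use the classical identity
$$
\wp(2u)=\frac{3(p')^2-4pp''}{48p},\qquad du=\frac{dt}{\sqrt{p(t)}} .
$$
For $p=4t^3-g_2t-g_3$ this is the duplication formula. The case of a quartic
follows by a M\"obius change of $t$, since the numerator is a multiple of the
Hessian covariant of $p$.
\end{proof}

\subsection{Block decomposition}\label{sec:kernel}
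Since $\phi\cdot\phi=0$, the product $\phi(P)\cdot\phi(P')$ vanishes to second
order on the diagonal. Hence
$$
\cK(P,P')=16\,\eta(P,P')\;\phi(P)\cdot\phi(P')
$$
is symmetric and is a holomorphic quadratic differential in each variable.

\begin{prop}\label{blocks}
There are numbers $\varepsilon_{j,l}$ of modulus one such that
\begin{multline*}
\cK=\sum_{j,l}\varepsilon_{j,l}Z_{j,l}\,q_{j,l}\otimes q_{j,l}
+5\bigl(2G-\tfrac13\bigr)(\alpha\,q_0\otimes q_0+\beta\,q_1\otimes q_1)\\
-5\bigl(2G+\tfrac16\bigr)(q_0\otimes q_1+q_1\otimes q_0).
\end{multline*}
\end{prop}

\begin{proof}
We have $\cK=\sum_J\cK_J$, where
$\cK_J=\sum_k\eta_{J\triangle I_k}\,\phi_k\otimes\phi_k$ is the component with
character $\chi_J$ in each variable. By \eqref{basis}, $\cK_J=0$ if $|J|=4$,
$\cK_{\{l+j,l-j\}}$ is a multiple of $q_{j,l}\otimes q_{j,l}$, and
$\cK_\emptyset$ is a symmetric tensor in $q_0,q_1$. In each case $\cK_J$ is
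determined by its restriction $R_J(t)\,dt^4$ to the diagonal.

Write $\phi_k=f_k\,dt$. Since
$\sum f_k(t)f_k(t')=-\frac12\sum(f_k(t)-f_k(t'))^2$, we get
\begin{equation}\label{RJ}
R_J=-\frac12\sum_k(f_k')^2+\sum_kf_k^2\,S_{J\triangle I_k}.
\end{equation}
Near $t=0$ we have $p_k=(\lambda_k-t)^{-1}+O(t^5)$. Thus, modulo $O(t^3)$,
\begin{equation}\label{taylor}
\begin{gathered}
f_k^2=c_k(\lambda_k-t),\qquad (f_k')^2=\frac{c_k}{4(\lambda_k-t)},\\
S_{I_k}=2\lambda_k^2G(\lambda_k-t)-\frac5{24(\lambda_k-t)^2}.
\end{gathered}
\end{equation}

\emph{The invariant block.} Insert \eqref{taylor} and
$c_k=\alpha\lambda_k+\lambda_k^2+\beta\lambda_k^3$ into \eqref{RJ}. Modulo
$O(t^3)$,
\begin{align*}
R_\emptyset&=\sum_kc_k\Bigl(2G\lambda_k^2(\lambda_k-t)^2
-\frac1{3(\lambda_k-t)}\Bigr)\\
&=10G(\alpha-2t+\beta t^2)-\tfrac53(\alpha+t+\beta t^2).
\end{align*}
As $(t^5-1)^2R_\emptyset$ is a polynomial of degree at most two, this gives the
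stated formula for $\cK_\emptyset$.

\emph{The blocks with $l=0$.} Let $J=\{j,-j\}$ and $\{j,r\}=\{1,2\}$. Since
$q_{j,0}^2=dt^4$ at $t=0$, the required coefficient is $R_J(0)$. It depends
linearly on $(c_k)$, so we compute it for $c_k=\lambda_k^m$, $m=1,2,3$. For
$k=0,\pm r,\pm j$, the set $J\triangle I_k$ is $\{r,-r\}$, $\{0,\mp r\}$,
$I_{\mp j}$ respectively. Taking the terms of \eqref{RJ} in this order, we
obtain
$$
R_J(0)=-\tfrac58\delta_{m1}+\tfrac14(x_j-1)+\tfrac12(x_r-1)\,x_{(m+2)r}
+\bigl(4G-\tfrac5{12}\bigr)x_{(m+3)j}.
$$
Now $x_j+x_r=-\frac12$, $x_jx_r=-\frac14$ and $2x_r^2=1+x_j$. So $R_J(0)$
equals $x_j+4G-\frac16$ for $m=2$, and $x_j(4G-\frac23)-1$ for both $m=1$ and
$m=3$. Since $w_0=\alpha+\beta$, the coefficient is $Z_{j,0}$. This computation
is valid for all complex $\alpha,\beta$.

\emph{The remaining blocks.} The substitution $t\mapsto\lambda_lt$ lifts to
$C$. It turns $\phi_{k+l}^2$ into $\lambda_k^2(1+w_{k+l})\,\omega_k^2$, and
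$q_{j,l}$ into a unimodular multiple of $q_{j,0}$. We are thus reduced to the
previous case, with $(\alpha,\beta)$ replaced by
$(\alpha\lambda_l^{-1},\beta\lambda_l)$, and hence with $w_0$ replaced by
$w_l$.
\end{proof}

\section{Proof of Theorems \ref{torus} and \ref{euclid}}\label{sec:proof}
We first express the second variation through a Beltrami differential, then
prove that it is non-negative, and finally adjust the periods.

\subsection{The second variation}
For a smooth $\C^n$-valued $(0,1)$-form $b=\db F+\bar\psi$ on $C$, put
$$
D(b)=\|\psi\|^2-\re\int_CF_z\cdot F_{\bar z}.
$$
Let $X$ be a conformal minimal immersion of an open subset of $C$ into $\R^n$,
possibly defined only up to translations, and let $\Phi=2\partial X$. Let $V$
be a smooth $\R^n$-valued function with compact support in that subset.

\begin{lemma}\label{second}
Define a Beltrami differential by $\mu=(V_{\bar z}\cdot\bar\Phi)/|\Phi|^2$, and
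write $\mu\Phi=\db F+\bar\psi$ on $C$. The second derivative of the area of
$X+sV$ at $s=0$ is $4Q(V)$, where
$$
Q(V)=\|\db(V-2\re F)\|^2+2D(\mu\Phi).
$$
\end{lemma}

\begin{proof}
The area density of a map $Y$ is $2(|Y_z|^4-|Y_z\cdot Y_z|^2)^{1/2}$. For
$Y=X+sV$, the coefficient of $s^2$ in it is
$2|V_z|^2-4|X_z\cdot V_z|^2/|X_z|^2$. Hence
$Q(V)=\|\db V\|^2-2\|\mu\Phi\|^2$. As $\mu\Phi$ is the pointwise orthogonal
projection of $\db V$ onto the line spanned by $\Phi$, we may write
$$
Q(V)=\|\db V\|^2-4\re\langle\db V,\mu\Phi\rangle+2\|\mu\Phi\|^2 .
$$
Let $F=F_1+iF_2$ with $F_1,F_2$ real. By Stokes' theorem,
$\langle\db U,\db W\rangle$ is real whenever $U$ and $W$ are real. Consequently
\begin{gather*}
\re\langle\db V,\mu\Phi\rangle=\langle\db V,\db F_1\rangle,\qquad
\|\mu\Phi\|^2=\|\db F_1\|^2+\|\db F_2\|^2+\|\psi\|^2,\\
\re\int F_z\cdot F_{\bar z}=\|\db F_1\|^2-\|\db F_2\|^2 .
\end{gather*}
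The lemma follows by completing the square.
\end{proof}

\subsection{Positivity of the blocks}
\begin{prop}\label{pos}
For every smooth Beltrami differential $\mu$ on $C$ we have $D(\mu\phi)\ge0$.
If equality holds, then $\mu=\db\xi$ for a smooth $(1,0)$ vector field $\xi$.
\end{prop}

\begin{proof}
For a holomorphic quadratic differential $q$ put $m(q)=\int\mu q$. Write
$\mu\phi=\db F+\bar\psi$. By \eqref{norm},
$$
\|\psi\|^2=\frac1{8A}\sum_{k,k'}|c_k|\,|m(\omega_k\omega_{k'})|^2 .
$$
Stokes' theorem gives $\int F_z\cdot\bar\psi=0$. So, by \eqref{schiffer},
$$
\int F_z\cdot F_{\bar z}=\int F_z\cdot\mu\phi
=-\frac1{16\pi}(m\otimes m)(\cK).
$$
Put $N=|m(q_0)|^2+|m(q_1)|^2$. Since $\omega_k^2=q_1-\lambda_kq_0$, we have
$\sum_k|m(\omega_k^2)|^2=5N$. Proposition \ref{blocks} now yields
\begin{multline*}
16\pi D(\mu\phi)\ge
\sum_{j,l}\Bigl(\kappa\bigl(|c_{l+j}|+|c_{l-j}|\bigr)-|Z_{j,l}|\Bigr)
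|m(q_{j,l})|^2\\
+5N\Bigl(\kappa\min_k|c_k|-0.365\,\bigl|2G-\tfrac13\bigr|
-\bigl|2G+\tfrac16\bigr|\Bigr).
\end{multline*}
All the coefficients are positive by Proposition \ref{num}. Thus
$D(\mu\phi)\ge0$, and equality forces $m$ to vanish on the basis
\eqref{basis}. In that case $\mu$ is $\db$-exact by Serre duality.
\end{proof}

\subsection{Closing the periods}
We now prove Theorem \ref{torus}. Let $T=\R^n/L$, $\Phi=(\phi,0,\dots,0)$ and
$X=\re\int\Phi$. Although $X$ is multivalued, its normal bundle and its Jacobi
operator $\mathcal J$ are well defined on $C$.

By Lemma \ref{second} and Proposition \ref{pos}, $Q\ge0$. If $Q(V)=0$, then
$\mu=\db\xi$, we may take $F=\Phi(\xi)$, and $V-2\re\Phi(\xi)$ is constant.
Since $\re\Phi(\xi)$ is tangent to $X$, the kernel of $\mathcal J$ consists
exactly of the normal parts $a^\perp$ of the vectors $a\in\R^n$. The map
$a\mapsto a^\perp$ is injective, for $X$ and for every other immersion, because
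$C$ has no nowhere vanishing vector field. Hence $\mathcal J$ has $n$ zero
eigenvalues and all its other eigenvalues are positive.

Let $\theta$ be a small $\R^n$-valued harmonic $1$-form on $C$. Let $V$ be a
small $C^{2,1/2}$ normal field of $X$, orthogonal to $\ker\mathcal J$. The
closed form $\re\Phi+\theta+dV$ is the differential of a multivalued immersion
$Y$, whose mean curvature vector $\vec H=\Delta Y$ is single-valued. Consider
the equation
$$
\Pi\bigl(\vec H+a^{\perp_Y}\bigr)=0,\qquad a\in\R^n,
$$
where $\Pi$ projects onto the normal bundle of $X$ and $\perp_Y$ onto that of
$Y$. Its linearization in $(V,a)$ at the origin is
$(V,a)\mapsto-\mathcal JV+a^\perp$, an isomorphism onto the $C^{0,1/2}$ normal
fields. By the implicit function theorem there is a solution $(V,a)$ for every
small $\theta$, and it tends to zero with $\theta$.

Since $\Pi$ is injective on the normal spaces of $Y$, we have
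$\vec H=-a^{\perp_Y}$. The form $dY$ is globally defined, so $\vec H$ has
integral zero with respect to the area of $Y$. Taking the product with $a$
gives $a^{\perp_Y}=0$. Thus $Y$ is minimal, and in particular smooth.

For small $\theta$, the $(n+1)$-st eigenvalue of the Jacobi operator of $Y$ is
still positive, while translations supply $n$ independent Jacobi fields. So $Y$
is stable and has no other Jacobi fields. Also
$\phi(P)\cdot\phi(P')=\sum c_k\omega_k(P)\omega_k(P')$ is not identically zero.
Failure of \eqref{hol} is an open condition on a pair of oriented tangent
planes, so $Y$ is not holomorphic.

The cohomology class of $dY$ ranges over an open subset of $H^1(C,\R^n)$.
Choose it in the dense subset $H^1(C,L\otimes\mathbb Q)$. If
$n\le10=\dim H^1(C,\R)$, we can also require that the periods span $\R^n$,
since this is an open dense condition. A suitable positive integer multiple of
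$Y$ has all its periods in $L$, and defines the required immersion into $T$.
\qed

\subsection{A complete surface in $\R^7$}\label{sec:euclid}
We turn to Theorem \ref{euclid}. Fix $P_0\in C$. Let $W$ be the space of
meromorphic functions with a pole of order at most $55$ at $P_0$ and no other
poles. By the Riemann--Roch theorem, $\dim W=51$, and $W$ separates points and
tangent vectors of $\Sigma=C\setminus\{P_0\}$.

For $h\in W$ the five forms $h\phi_k$ have no residues, and they have $50$
periods in all. So there is $h\neq0$ for which $h\phi$ is the differential of a
meromorphic map. The map $X'=\re\int h\phi$ is then a minimal immersion of
$\Sigma$ into $\R^5$, branched at the zeros of $h$. It is proper, because the
leading Laurent coefficient of $\int h\phi$ at the pole $P_0$ is a non-zero
isotropic vector. For $f\in W$ put
$$
X=(X',\re f,\im f),\qquad \Phi=2\partial X=(h\phi,\,df,\,-i\,df).
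$$

We claim that $X$ is an embedding for almost every $f$. It is an immersion if
$df\ne0$ at the finitely many zeros of $h$. Next, consider the real analytic
set
$$
B=\{(P,P')\in\Sigma^2:\ P\ne P',\ X'(P)=X'(P')\}.
$$
Suppose that $\dim B\ge2$. Since $X'$ has discrete fibres, there is then a
local conformal or anticonformal map $\sigma$ without fixed points such that
$X'\circ\sigma=X'$. The Gauss map satisfies $[\phi]\circ\sigma=[\phi]$ or
$[\phi]\circ\sigma=[\bar\phi]$. The first is impossible, since the ratios
$\phi_j/\phi_k$ generate the function field of $C$. In the second case,
squaring the coordinates shows that the plane in $\C^5$ spanned by
$$
(c_k)=(\alpha\lambda_k+\lambda_k^2+\beta\lambda_k^3),\qquad
(c_k\lambda_k)=(\alpha\lambda_k^2+\lambda_k^3+\beta\lambda_k^4)
$$
is invariant under conjugation. But
$(\bar c_k)=(\beta\lambda_k^2+\lambda_k^3+\alpha\lambda_k^4)$ does not lie in
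this plane, because $\alpha\neq0$ and $\alpha\ne\beta$. Hence $B$ is a
countable union of points and arcs. Each pair in $B$ excludes a complex
hyperplane $\{f(P)=f(P')\}$ of $W$, and the union of these hyperplanes has
measure zero. This proves the claim.

For such $f$, the map $X$ is a proper minimal embedding. It has finite total
curvature because $\Phi$ is meromorphic on $C$. It is not holomorphic, since
$\Phi(P)\cdot\Phi(P')=h(P)h(P')\,\phi(P)\cdot\phi(P')$. Finally, if $\mu$ has
compact support in $\Sigma$, then
$$
D(\mu\Phi)=D\bigl((h\mu)\phi\bigr)+D\bigl((\mu\,df,\,-i\mu\,df)\bigr).
$$
The first term is non-negative by Proposition \ref{pos}. In the second, the
contributions of the two components to $F_z\cdot F_{\bar z}$ cancel, so it is
non-negative as well. By Lemma \ref{second}, $X$ is stable. \qed

\begin{remark}\label{branched}
Taking $f=0$ in the last step shows that $X'$ is stable under compactly
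supported variations which vanish near its branch points. It is a complete
non-holomorphic branched minimal surface of finite total curvature in $\R^5$.
\end{remark}

\section{Numerical verification}\label{sec:num}
\subsection{The constants $\kappa$ and $G$}
The quartic $p_0$ has invariants $g_2=5/6$ and $g_3=25/432$, and these are the
invariants of $\Gamma$ \cite[\S20.6]{WW}. The roots of $4x^3-g_2x-g_3$ are
$$
e_1=\frac{5+3\sqrt5}{24},\qquad e_2=\frac{5-3\sqrt5}{24},\qquad
e_3=-\frac5{12}.
$$
Put $d=e_1-e_3=(5+\sqrt5)/8$. The modulus is
$\mathsf k=\sqrt{(e_2-e_3)/d}=(\sqrt5-1)/2$, and the complementary modulus is
$\mathsf k'=\sqrt{\mathsf k}$. Let $\mathsf K,\mathsf K',\mathsf E$ be the usual
complete elliptic integrals. The lattice $\Gamma$ is rectangular, with
half-periods $u_1=\mathsf K/\sqrt d$ and $i\mathsf K'/\sqrt d$, and
$\zeta(u_1)/u_1=d\,\mathsf E/\mathsf K-e_1$ \cite[\S18.9]{AS}. Periodicity
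under $2u_1$ gives $\zeta(u_1)/u_1=G+\pi/A$. Therefore
$$
\kappa=\frac{\pi d}{2\mathsf K\mathsf K'}=\frac{2dMM'}{\pi},\qquad
G=d\,\frac{\mathsf E}{\mathsf K}-e_1-\frac\kappa2 ,
$$
where $M$ and $M'$ are the arithmetic-geometric means of $(1,\mathsf k')$ and
$(1,\mathsf k)$. At every step of the iteration
$(a,b)\mapsto(\frac{a+b}2,\sqrt{ab})$, the mean lies between $a_\nu$ and
$b_\nu$. To within $10^{-7}$ the iterates are as follows.
\begin{center}
\begin{tabular}{|c||c|c||c|c|}\hline
$\nu$&$a_\nu$ for $M$&$b_\nu$ for $M$&$a_\nu$ for $M'$&$b_\nu$ for $M'$\\\hline
0&1&0.7861514&1&0.6180340\\
1&0.8930757&0.8866518&0.8090170&0.7861514\\
2&0.8898637&0.8898579&0.7975842&0.7975022\\
3&0.8898608&0.8898608&0.7975432&0.7975432\\\hline
\end{tabular}
\end{center}
Gauss's formula \cite[\S17.6]{AS}, applied to the iterates for $M$, gives
$$
\frac{\mathsf E}{\mathsf K}=1-\sum_{\nu\ge0}2^{\nu-1}(a_\nu^2-b_\nu^2)
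=1-0.1909830-0.0114328-0.0000206-\dots,
$$
where the omitted terms add up to less than $10^{-9}$. With errors below
$10^{-5}$, we obtain
\begin{equation}\label{values}
\kappa=0.40867,\qquad G=0.02923 .
\end{equation}

\subsection{Proof of Proposition \ref{num}}
We have $w_l=-0.01\cos(2\pi l/5)+0.72\,i\sin(2\pi l/5)$. To five decimal
places,
\begin{gather*}
w_0=-0.01,\quad w_{\pm1}=-0.00309\pm0.68476\,i,\quad
w_{\pm2}=0.00809\pm0.42321\,i,\\
|c_0|=0.99,\qquad |c_{\pm1}|=1.20943,\qquad |c_{\pm2}|=1.09332 .
\end{gather*}
By \eqref{Z} and \eqref{values}, with errors below $10^{-4}$,
$$
Z_{1,l}=0.25926-1.16988\,w_l,\qquad Z_{2,l}=-0.85877-0.55524\,w_l .
$$
The next table lists the two sides of \eqref{ineq1}, with errors below
$2\cdot10^{-4}$.
\begin{center}
\begin{tabular}{|c|c||c|c|}\hline
$j$&$l$&$|Z_{j,l}|$&$\kappa(|c_{l+j}|+|c_{l-j}|)$\\\hline
1&$0$&0.2710&0.9885\\
1&$\pm1$&0.8431&0.8514\\
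1&$\pm2$&0.5545&0.9411\\\hline
2&$0$&0.8532&0.8936\\
2&$\pm1$&0.9376&0.9411\\
2&$\pm2$&0.8947&0.8988\\\hline
\end{tabular}
\end{center}
In every row the gap exceeds $3\cdot10^{-3}$, which proves \eqref{ineq1}. In
\eqref{ineq2} the left side is less than $0.326$ and the right side is greater
than $0.404$. \qed

\begin{remark}
The most symmetric choice $\alpha=\beta=0$ just fails: for $j=2$ the two sides
of \eqref{ineq1} become $0.8588$ and $0.8173$. This is why the weights in
\eqref{data} break the fivefold symmetry of $C$.
\end{remark}

\end{document}
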